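\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathbb K}
\newcommand{\ii}{\mathrm i}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\fp}{\mathfrak p}
\newcommand{\by}{\mathbf y}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Rm}{Rm}

\begin{document}

\title{Neck analysis of harmonic maps to all orders and its applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We expand a bubbling sequence of harmonic maps from a surface to every order on the neck, with the optimal remainder. If the domain is closed, the target is real analytic and one bubble forms, the logarithmic term of the expansion is of second order, and its size is given by a complex sectional curvature of the target. Examples show that neither closedness nor analyticity can be dropped. As an application, the energy identity holds exactly along such a sequence. Hence the energies of harmonic spheres in an analytic manifold do not accumulate below three times the least one.
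\end{abstract}
\maketitle

\section{Introduction}

Throughout, $N$ is a closed Riemannian manifold, isometrically embedded in a Euclidean space. A map from a surface to $N$ is harmonic if it is critical for
\[
E(u)=\frac12\int|\nabla u|^2 .
\]
Because of conformal invariance, an energy bound does not give compactness, and bubbles may split off \cite{SU}. We work in the setting of Yin \cite{Yin}. Thus $u_i:B_1\subset\C\to N$ are harmonic maps of bounded energy such that

(i) $u_i\to u_\infty$ smoothly on compact subsets of $\bar B_1\setminus\{0\}$;

(ii) for some $\lambda_i\to0$, the maps $u_i(\lambda_iz)$ converge smoothly on compact subsets of $\C$ to a nonconstant map $\omega$;

(iii) no other bubble forms.

Both $u_\infty$ and $\tilde\omega(z)=\omega(1/\bar z)$ extend smoothly over the origin. The energy identity and the no-neck theorem \cite{DT,Pa,QT,LW} say that the neck $B_\delta\setminus B_{\lambda_i/\delta}$ carries neither energy nor oscillation as $i\to\infty$ and then $\delta\to0$. In particular $u_\infty(0)=\tilde\omega(0)=:p_\infty$.

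Fix a small $\delta$. On the neck put
\[
z=\sqrt{\lambda_i}\,e^{\zeta},\qquad \zeta=s+\ii\theta,\qquad \eta=|z|+\lambda_i/|z|=\sqrt{\lambda_i}\,(e^s+e^{-s}).
\]
A function is $O(\eta^m)$ if it and each of its derivatives in $(s,\theta)$ are bounded by $C\eta^m$, with $C$ independent of $i$. The main theorem of \cite{Yin} states that for every $\varepsilon>0$
\begin{equation}\label{eq:yin}
u_i=p_i+q_is+\sqrt{\lambda_i}\,\re(\alpha_ie^\zeta+\gamma_ie^{-\zeta})+O(\eta^{2-\varepsilon}),\qquad |q_i|\le C\sqrt{\lambda_i}.
\end{equation}
Here $\alpha_i=a_i-\ii b_i$ and $\gamma_i=c_i+\ii d_i$ in the notation of that paper. They converge to
\[
\alpha=2\partial_zu_\infty(0),\qquad \gamma=2\partial_{\bar z}\tilde\omega(0),
\]
and $|q_i|^2/\lambda_i\to2\alpha\cdot\gamma$, the dot being complex bilinear. No further description of $q_i$ is given there. Recently Qian and Yin \cite{QY} improved the remainder to $O(\eta^2)$, and noted that their argument reaches order $3-\varepsilon$. For homogeneous $N$ they used Killing fields to prove $|q_i|\le C\lambda_i$, and so $\alpha\cdot\gamma=0$.

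We ask how far the expansion can be continued, and what $q_i$ is for a general target. First we normalize the coefficients. Let
\[
h_{i,n}=\re(\alpha_{i,n}e^{n\zeta}+\gamma_{i,n}e^{-n\zeta}),
\]
and define $p_i,q_i,\alpha_{i,n},\gamma_{i,n}$ by requiring that $u_i$ and the series
\begin{equation}\label{eq:central}
p_i+q_is+\sum_{n\ge1}\lambda_i^{n/2}h_{i,n}
\end{equation}
have the same Cauchy data on the central circle $\{s=0\}$. Let $\cP_k$ be the finite dimensional space spanned by
\[
s^\ell e^{j\zeta+j'\bar\zeta},\qquad \ell\ge0,\quad j,j'\in\mathbb Z,\quad \ell+|j|+|j'|\le k.
\]

\begin{thm}\label{thm:exp}
Let $u_i$ satisfy (i)--(iii). There are $V_{i,k}$ with components in $\cP_k$, bounded independently of $i$ for each $k$, such that for every $m\ge1$
\begin{equation}\label{eq:exp}
u_i=p_i+\sum_{k=1}^m\lambda_i^{k/2}V_{i,k}+O(\eta^{m+1}).
\end{equation}
Each sequence $h_{i,k}$ is bounded, $V_{i,1}=\lambda_i^{-1/2}q_is+h_{i,1}$, and for $k\ge2$ the difference $V_{i,k}-h_{i,k}$ is determined by $p_i$ and the earlier terms through the recursion \eqref{eq:rec}. Moreover,
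\begin{equation}\label{eq:poho}
|q_i|^2=2\sum_{n\ge1}n^2\lambda_i^n\,\alpha_{i,n}\cdot\gamma_{i,n}=2\lambda_i\,\alpha_{i,1}\cdot\gamma_{i,1}+O(\lambda_i^2).
\end{equation}
\end{thm}

Although $V_{i,k}$ contains powers of $s$, no logarithm is lost in the remainder. The exponent $m+1$ is optimal, since for fixed $z$ the limit of \eqref{eq:exp} is Taylor's formula for $u_\infty$.

The size of $q_i$ turns out to be a global matter. Let $M$ be a closed Riemannian surface. We say that harmonic maps $u_i:M\to N$ of bounded energy \emph{have a single bubble} if they converge smoothly away from one point and, in an isothermal coordinate centered there, $u_i(\xi_i+\cdot)$ satisfy (i)--(iii) for some $\xi_i\to0$. Let $\Rm$ be the curvature tensor of $N$ at $p_\infty$, extended complex multilinearly. Its sign is such that $\Rm(X,Y,X,Y)$ is the sectional curvature for orthonormal $X,Y$.

\begin{thm}\label{thm:q}
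Let $M$ be closed, let $N$ be real analytic, and let $u_i:M\to N$ have a single bubble. Then $|q_i|\le C\lambda_i$ and $\alpha\cdot\gamma=0$. If $q_i^\top$ is the projection of $q_i$ to $T_{p_\infty}N$, then
\begin{equation}\label{eq:curv}
\lim_{i\to\infty}\frac{|q_i^\top|^2}{\lambda_i^2}=-\frac12\Rm(\alpha,\gamma,\bar\alpha,\bar\gamma).
\end{equation}
\end{thm}

So on closed surfaces the estimate of \cite{QY} needs no symmetry. Formula \eqref{eq:curv} gives a further obstruction to bubbling, namely $\Rm(\alpha,\gamma,\bar\alpha,\bar\gamma)\le0$. For weakly conformal maps to homogeneous spaces, \cite{QY} shows that the tangent planes of $u_\infty$ and $\omega$ are isoclinic. Positive isotropic curvature, in the sense of \cite{MM}, forces more.

\begin{cor}\label{cor:pic}
In Theorem \ref{thm:q}, suppose that $u_\infty$ is weakly conformal and that $N$ has positive isotropic curvature at $p_\infty$. Then $\alpha\wedge\gamma=0$. If $\alpha,\gamma\neq0$, the tangent planes of $u_\infty$ and $\omega$ at $p_\infty$ coincide.
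\end{cor}

One might hope that $\alpha\cdot\gamma=0$ for every target and domain. This is false, and the catenoid neck described in \cite{Yin} does occur.

\begin{thm}\label{thm:ex}
There are weakly conformal harmonic maps with $\alpha\cdot\gamma>0$, and hence with $|q_i|$ comparable to $\sqrt{\lambda_i}$, in each of the following settings.

(a) The maps $u_i:B_1\to N$ satisfy (i)--(iii), and $N$ is real analytic.

(b) The maps $u_i:S^2\to N$ have a single bubble, and $N$ is smooth.
\end{thm}

Our application concerns the conjecture of Simon and Lin that the energies of harmonic spheres in an analytic manifold form a discrete set (see \cite{Ru}). Let $E_{\min}$ be the least energy of a nonconstant harmonic sphere in $N$. Simon's theorem \cite{Si} gives discreteness below $2E_{\min}$. Rupflin \cite{Ru} excluded accumulation at $2E_{\min}$ when $\dim N=3$, under nondegeneracy and transversality assumptions. Related results for surfaces of positive genus are in \cite{Ru2}.

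\begin{thm}\label{thm:energy}
Under the assumptions of Theorem \ref{thm:q},
\[
E(u_i)=E(u_\infty)+E(\omega)\qquad\text{for all large }i.
\]
\end{thm}

\begin{cor}\label{cor:spec}
Let $N$ be real analytic. The energies of harmonic maps $S^2\to N$ have no accumulation point below $3E_{\min}$. For any closed Riemannian surface $M$, the energies of harmonic maps $M\to N$ have no accumulation point below $2E_{\min}$.
\end{cor}

\begin{rem}
We do not prove the full conjecture. With several bubbles, our method would require Proposition \ref{prop:sard} for functions of several neck lengths, which we have not established.
\end{rem}

The proof of Theorem \ref{thm:exp} continues the bootstrap of \cite{Yin,QY}. For Theorems \ref{thm:q} and \ref{thm:energy} we combine a finite dimensional reduction, as in \cite{Si}, with an idea from Il'yashenko's work on Dulac's problem \cite{Il}. The reduced energy need not be analytic in $\lambda_i$. However, it extends to a large complex domain in the length of the neck, and is therefore determined by its asymptotic expansion. Classes of this kind in several variables appear in \cite{KRS}.

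Section \ref{sec:pre} collects preliminaries, and Section \ref{sec:key} proves Theorem \ref{thm:exp}. Section \ref{sec:qa} studies the quasianalytic class, and Section \ref{sec:cx} shows that the neck belongs to it. The results on analytic targets are proved in Section \ref{sec:an}, and the examples are constructed in Section \ref{sec:ex}.

\section{Preliminaries}\label{sec:pre}

\subsection{Known neck analysis}
The neck is $[-T_i,T_i]\times S^1$ with $T_i=\log(\delta/\sqrt{\lambda_i})$. The operators $\nabla$ and $\triangle$ refer to the flat cylinder. We write $\partial=\frac12(\partial_s-\ii\partial_\theta)$ and $\bar\partial=\frac12(\partial_s+\ii\partial_\theta)$. The harmonic map equation has the form
\begin{equation}\label{eq:hm}
\triangle u=A(u)(\nabla u,\nabla u)=4A(u)(\partial u,\bar\partial u)
\end{equation}
with $A$ smooth and symmetric. Here $A$ is a smooth extension of the second fundamental form or, in local coordinates on $N$, is given by the Christoffel symbols. Section \ref{sec:key} applies to both versions.

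From \eqref{eq:yin} we use only the consequence
\begin{equation}\label{eq:grad}
\nabla u_i=O(\eta).
\end{equation}
Its constants do not increase when $\delta$ is decreased. Since $u_i$ is harmonic on a disk, its Hopf differential is holomorphic there. This gives the Pohozaev identity
\begin{equation}\label{eq:hopf}
\int_{\{s\}\times S^1}\partial u_i\cdot\partial u_i\,d\theta=0.
\end{equation}

\subsection{Polynomials on the cylinder}
An element of $\cP_k$ has only Fourier modes $|n|\le k$ in $\theta$, and its product with $\lambda_i^{k/2}$ is $O(\eta^k)$. Also $\cP_a\cP_b\subset\cP_{a+b}$. The next lemma is the reason why no logarithm is lost.

\begin{lem}\label{lem:null}
If $X\in\cP_a$, $Y\in\cP_b$ and $Z\in\cP_c$, then $X\,\partial Y\,\bar\partial Z\in\triangle\cP_{a+b+c}$.
\end{lem}

\begin{proof}
We may take $X,Y,Z$ to be monomials. Write $Y=s^{\ell_Y}e^{j_Y\zeta+j'_Y\bar\zeta}$, so that $\partial Y=j_YY+\frac12\ell_YY/s$. Consider a monomial $s^\ell e^{j\zeta+j'\bar\zeta}$ in the product, and suppose $j=0$. Either it comes from the second term of $\partial Y$, and a power of $s$ has been lost, or $j_Y\ne0$, and then $|j|<|j_X|+|j_Y|+|j_Z|$. The same holds for $j'$ and $Z$, and the two losses add. Hence $\ell+|j|+|j'|+\varrho\le a+b+c$, where $\varrho$ is the number of zeros among $j,j'$. Now
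\[
\triangle\big(P(s)e^{j\zeta+j'\bar\zeta}\big)=\big((\partial_s+2j)(\partial_s+2j')P\big)e^{j\zeta+j'\bar\zeta},
\]
and $(\partial_s+2j)(\partial_s+2j')$ maps the polynomials of degree at most $\ell+\varrho$ onto those of degree at most $\ell$.
\end{proof}

Let vectors $p,\kappa$ be given, together with combinations $h_n$ of $e^{\pm n\zeta}$ and $e^{\pm n\bar\zeta}$ for $n\ge1$. We define a formal solution $U=p+\sum_{k\ge1}\epsilon^kV_k$ of \eqref{eq:hm} by $V_1=\kappa s+h_1$ and, for $k\geq2$,
\begin{equation}\label{eq:rec}
V_k=W_k+h_k,\qquad \triangle W_k=S_k,\qquad W_k=\partial_sW_k=0\ \text{ on }\{s=0\}.
\end{equation}
Here $S_k$ is the coefficient of $\epsilon^k$ in the Taylor expansion of $A(U)(\nabla U,\nabla U)$, which involves only $V_1,\dots,V_{k-1}$. By induction and Lemma \ref{lem:null}, $S_k\in\triangle\cP_k$. Harmonic functions with modes $|n|\le k$ lie in $\cP_k$, so $V_k\in\cP_k$.

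Give $\kappa$ weight $1$ and $h_n$ weight $n$. Then $V_k$ is a homogeneous polynomial of weight $k$ in $\kappa,h_1,\dots,h_k$. Its coefficients are polynomials in the derivatives of $A$ at $p$.

\section{The key lemma and the expansion to all orders}\label{sec:key}

We omit the subscript $i$. The following variant of \cite[Lemma 3.1]{Yin} identifies the harmonic part of a function from its data on the central circle.

\begin{lem}\label{lem:key}
Let $m\ge1$ and $b=m+\frac12$. Suppose $R=O(\eta^0)$ and $\triangle R=O(\eta^b)$ on the neck. Let $H$ be the harmonic function with modes $|n|\le m$ whose Cauchy data on $\{s=0\}$ agree with those of $R$ in these modes. Then $R-H=O(\eta^b)$.
\end{lem}

\begin{proof}
For $|n|\le m$, the $n$-th Fourier coefficient of $R-H$ is
\[
\int_0^s\frac{\sinh n(s-s')}{n}(\triangle R)_n(s')\,ds',
\]
with kernel $s-s'$ when $n=0$. The kernel is bounded by $e^{m|s-s'|}$ and $b>m$, so the integral is bounded by $C\eta^b$. In particular $H$ is bounded, and so is each of its derivatives.

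Let $w(s)$ be the $L^2(S^1)$ norm of the sum of the modes $|n|>m$ of $R$. Where $w>0$ we have $w''\ge(m+1)^2w-C\eta^b$. Also $(\eta^b)''\le b^2\eta^b$, and $\eta\ge\delta$ at both ends. The maximum principle gives $w\le C\eta^b$. Interior estimates on cylinders of unit length now prove the lemma away from the ends. Near the ends $\eta$ is comparable to $\delta$, and the claim is immediate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exp}]
Define $V_k$ by \eqref{eq:rec} from the data \eqref{eq:central}, with $\kappa=q/\sqrt\lambda$. Put
\[
R_m=u-p-\sum_{k\le m}\lambda^{k/2}V_k.
\]
By \eqref{eq:grad}, $\kappa$ is bounded and $R_0=O(\eta)$. We show by induction that $h_m$ and $V_m$ are bounded and that $R_m=O(\eta^{m+1/2})$.

Assume this below $m$. By \eqref{eq:grad} and Taylor's formula,
\[
A(u)(\nabla u,\nabla u)=\sum_{k=2}^m\lambda^{k/2}S_k+O(\eta^{m+1/2}),
\]
and $W_m$ is bounded (we set $W_1=0$). So Lemma \ref{lem:key} applies to $R=R_{m-1}-\lambda^{m/2}W_m$. By the choice of Cauchy data, $H=\lambda^{m/2}h_m$ for $m\ge2$, and $H=qs+\sqrt\lambda\,h_1$ for $m=1$. Thus $R_m=R-H=O(\eta^{m+1/2})$. Since $H$ is bounded at $s=\pm T$ and $\sqrt\lambda\,e^T=\delta$, the coefficients of $h_m$ are bounded. This completes the induction.

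Now $R_m=\lambda^{(m+1)/2}V_{m+1}+R_{m+1}=O(\eta^{m+1})$, which is \eqref{eq:exp}. On the central circle,
\[
2\partial u=q+\sum_{n\geq1} n\lambda^{n/2}(\alpha_ne^{\ii n\theta}-\gamma_ne^{-\ii n\theta}).
\]
Hence \eqref{eq:hopf} is the first equality in \eqref{eq:poho}. The modes $|n|\ge2$ of $\partial u$ there are those of $\partial R_1=O(\lambda)$, which gives the second.
\end{proof}

\section{A quasianalytic class}\label{sec:qa}

\subsection{Functions of the length of the neck}
For complex $T$ and $0<r\le\frac13$ put
\[
\mu=e^{-T},\qquad \nu=Te^{-T},\qquad \Omega_r=\{\re T>1,\ |\nu|<r\}.
\]
Then $|\mu|\le|\nu|$ in $\Omega_r$, and $|\nu|=r$ on $\partial\Omega_r$. Given a complex Banach space, let $\cB_r$ consist of the bounded holomorphic maps $f$ from $\Omega_r$ to this space with the following property. For each $m$ there is a polynomial $P_mf$ in $(\mu,\nu)$, of degree less than $m$, such that $f-P_mf=O(|\nu|^m)$. This polynomial is unique, because no nonzero polynomial of degree less than $m$ is $O(\nu^m)$ as $T\to+\infty$.

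\begin{lem}\label{lem:closed}
The coefficients of $P_mf$ and the function $(f-P_mf)/\nu^m$ are bounded by $C(m,r)\sup|f|$. In particular $\cB_r$ is closed under uniform limits.
\end{lem}

\begin{proof}
Applying linear functionals, we may assume that $f$ is scalar. Write $P=P_mf$, and let $\|P\|$ be a norm on its coefficients. The function $(f-P)/\nu^m$ is bounded and holomorphic, so the Phragm\'en--Lindel\"of principle gives
\[
|f-P|\le r^{-m}(\sup|f|+C\|P\|)\,|\nu|^m .
\]
It remains to bound $\|P\|$. If there were functions with $\sup|f|\to0$ and $\|P\|=1$, a limit $P\neq0$ would satisfy $|P|\le C|\nu|^m$. This is impossible.
\end{proof}

Let $y$ range over a ball in a complex Banach space. We say that $G(y,T)$ is \emph{of class $\cB$} if, for some $r$, it is bounded and holomorphic and each $G(y,\cdot)$ lies in $\cB_r$. By Lemma \ref{lem:closed}, the coefficients of $P_mG$ are then bounded and holomorphic in $y$, and the remainders are uniform. We write $G(y,\infty)$ for the constant term.

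If $y(x,T)$ is of class $\cB$ with values in a smaller ball, then so is $G(y(x,T),T)$. Indeed, up to $O(|\nu|^m)$ it equals $(P_mG)(P_my,\mu,\nu)$, which is holomorphic in $(\mu,\nu)$ near the origin.

Besides $\partial_T$, there is a formal derivative in $T$ which holds $\mu$ fixed, namely $\mu\partial_\nu$. We need it only to finite order, and set
\[
\cD G=\mu\,\partial_\nu P_5G .
\]
Since $\mu\partial_\nu$ does not lower the order of vanishing at $\mu=\nu=0$, the operator $\cD$ obeys the product and chain rules up to $O(|\nu|^5)$.

\begin{prop}\label{prop:sard}
Let $F(x,T)$ be a scalar function of class $\cB$ near $x=0\in\C^d$. Suppose that $x_i\to0$, that $T_i\to+\infty$ are real, and that $\partial_xF=0$ and $\partial_TF=0$ at $(x_i,T_i)$. Then, with $\mu_i=e^{-T_i}$ and for all large $i$,
\[
F(x_i,T_i)=F(0,\infty),\qquad |\cD F(x_i,T_i)|\le\mu_i^{9/2}.
\]
\end{prop}

The proof follows the classical local theory of analytic sets, in a ring which we now introduce.

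\subsection{Weierstrass division}
For large $K$ consider the connected open sets
\[
U_K=\{(x,T)\in\C^d\times\C:\ |x|<1/K,\ \re T>K\log(2+|T|)\}.
\]
Let $\cA_d$ be the ring of germs, as $K\to\infty$, of holomorphic functions $f$ on $U_K$ which have an expansion
\[
\hat f=\sum_{k\ge k_0}\mu^kf_k,\qquad k_0\in\mathbb Z,\quad f_k\in\C\{x,1/T\}[T].
\]
This means that for each $m$ we have $|f-\sum_{k\le m}\mu^kf_k|\le|\mu|^{m+1/2}$ on $U_K$ for some $K=K(m)$. Note that $|\mu|\le|T|^{-K}$ on $U_K$. The ring contains the scalar functions of class $\cB$. By Cauchy's estimates it is stable under $\partial_x$ and $\partial_T$.

Call $f$ \emph{regular of order $b$ in $x_d$} if $k_0=0$, $f_0\in\C\{x,1/T\}$, and the restriction $f_*(x_d)$ of $f_0$ to $x_1=\dots=x_{d-1}=1/T=0$ vanishes to order exactly $b$ at the origin.

\begin{lem}\label{lem:div}
(a) If $f\ne0$, then some $\mu^kT^jf$ is regular in $x_d$ after a linear change of $x$.

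(b) If $f$ is regular of order $b$, then every $g\in\cA_d$ equals $Qf+R$, where $Q\in\cA_d$ and $R\in\cA_{d-1}[x_d]$ has degree less than $b$.

(c) $\cA_0$ is a field.
\end{lem}

\begin{proof}
(a) It suffices to show that $\hat f=0$ implies $f=0$. This is Il'yashenko's argument. Each Taylor coefficient of $f$ at $x=0$ is bounded on a fixed domain $\{\re T>K\log(2+|T|)\}$, and decays faster than every exponential along the real axis. For large $C$, the map $w\mapsto w+C\sqrt{1+w}$ sends the right half plane into that domain. A bounded holomorphic function on the half plane with such decay vanishes identically, by the Phragm\'en--Lindel\"of theorem.

(b) Write $x=(x',x_d)$. For small $\rho$, the map $(Q,R)\mapsto Qf_*+R$ is an isomorphism
\[
H^\infty(|x_d|<\rho)\oplus\C[x_d]_{<b}\to H^\infty(|x_d|<\rho).
\]
For $(x',T)\in U_K$ with $K\ge K(\rho)$, the function $f(x',\cdot,T)$ is uniformly close to $f_*$. So the same map with $f$ in place of $f_*$ has a uniformly bounded inverse, holomorphic in $(x',T)$. This gives holomorphic $Q$ and $R$, which by uniqueness do not depend on $\rho$.

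Ordinary Weierstrass division by $f_0$ in $\C\{x,1/T\}$ gives, recursively in the power of $\mu$, formal series with $\hat g=\hat Q\hat f+\hat R$. Their truncations at order $m$ satisfy $g-Q^{(m)}f-R^{(m)}=O(|\mu|^{m+1})$ up to a power of $T$, on some $U_K$. The bounded inverse, for a small enough $\rho$, gives the same estimate for $Q-Q^{(m)}$ and $R-R^{(m)}$. Hence $Q$ and $R$ have the required expansions.

(c) This is the argument of (a) and (b) with no variable $x$ and $b=0$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:sard}}

\begin{lem}\label{lem:der}
Let $\iota:\cA_d\to\K$ be a homomorphism of $\C$-algebras into a field. Suppose that $\iota(\partial_TF)=0$ and $\iota(\partial_{x_j}F)=0$ for all $j$. Then $\iota F\in\C$. Moreover $XF=0$ for every $\C$-linear $X:\cA_d\to\K$ satisfying $X(fg)=\iota f\,Xg+\iota g\,Xf$.
\end{lem}

\begin{proof}
Let $\fp=\ker\iota$. Apply Lemma \ref{lem:div}(a) for $j=d,d-1,\dots$ as long as $\fp\cap\cA_j\ne0$. After a linear change of $x$ we find $c\ge0$ with $\fp\cap\cA_c=0$, and for each $j>c$ an element $g_j\in\fp\cap\cA_j$ regular in $x_j$.

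Division by $g_d,\dots,g_{c+1}$ shows that $\cA_d/\fp$ is a finite $\cA_c$-module. So the fraction field $L$ of $\iota\cA_d$ is a finite extension of the fraction field $L_0$ of $\iota\cA_c\cong\cA_c$. Division by the squares $g_j^2$ shows that
\begin{equation}\label{eq:p2}
\cA_d=\cA_c[x_{c+1},\dots,x_d]+\fp^2 .
\end{equation}

Let $X$ be as in the statement. Its restriction to $\cA_c$ extends uniquely to a derivation $\tilde X:L\to\K$. We claim that
\[
\tilde X(\iota f)=Xf+\sum_{j>c}\big(\tilde X(\iota x_j)-Xx_j\big)\,\iota(\partial_{x_j}f)\qquad\text{for all }f\in\cA_d.
\]
Both sides obey the product rule, so both vanish on $\fp^2$. They agree on $\cA_c$ and on each $x_j$, so the claim follows from \eqref{eq:p2}. In particular $\tilde X(\iota F)=XF$.

Take for $X$ the maps $\iota\circ\partial_T$ and $\iota\circ\partial_{x_j}$ with $j\le c$. The corresponding $\tilde X$ preserve $L_0$ and annihilate $\iota F$. Applying them to the monic minimal polynomial of $\iota F$ over $L_0$, we see by minimality that they annihilate its coefficients. These coefficients are meromorphic functions of $(x_1,\dots,x_c,T)$ with zero differential, hence constants. So $\iota F\in\C$, and then $XF=\tilde X(\iota F)=0$ for every $X$.
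\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sard}]
It suffices to prove the conclusions for almost all $i$ with respect to an arbitrary free ultrafilter. Let $\iota f$ be the class of the sequence $f(x_i,T_i)$, in each of the following two fields.

First let $\K$ be the ultrapower of $\C$. By Lemma \ref{lem:der}, $F(x_i,T_i)$ equals one constant for almost all $i$. This constant is the limit $F(0,\infty)$.

Next let $\K$ be Robinson's asymptotic field. It consists of the sequences which are almost everywhere bounded by some power of $1/\mu_i$, modulo those which are almost everywhere bounded by $\mu_i^m$ for each $m$. A formal series $\sum\mu^kf_k$ has a value in $\K$, namely the unique element which differs from its $m$-th partial sum at $(x_i,T_i)$ by $O(\mu_i^m)$ for every $m$. It is obtained by truncating at an order which tends to infinity slowly enough.

Taking values is a ring homomorphism, and the value of $\hat f$ is $\iota f$. Hence the value $Xf$ of $\sum\mu^k\partial_Tf_k$ obeys the product rule, and $XF=0$ by Lemma \ref{lem:der}. Since $\cD F$ is the part $k\le4$ of this series for $F$, the estimate follows.
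\end{proof}

\section{Necks of complex length}\label{sec:cx}

From here until the end of Section \ref{sec:an}, $N$ is real analytic. We use normal coordinates centered at $p_\infty$. The metric $g$ and the coefficients $A$ in \eqref{eq:hm} extend holomorphically near the origin, and
\begin{equation}\label{eq:normal}
g(x)(X,Y)=X\cdot Y-\tfrac13\Rm(x,X,x,Y)+O(|x|^3),\qquad A(0)=0.
\end{equation}

\subsection{The boundary value problem}
Let $Y$ be the Hilbert space of data $y=(p,\kappa,\phi^+,\phi^-)$, where $p,\kappa$ are complex vectors and $\phi^\pm\in H^{5/2}(S^1)$ are complex vector valued with mean zero. In this section a subscript $n$ on $u$, $f$ or $\phi^\pm$ denotes a Fourier coefficient.

For $T\in\Omega_{1/3}$, let $C_T$ be the polygonal path from $-T$ through $-\ii\im T$ and $\ii\im T$ to $T$. It passes through $0$, and $\re s$ is nondecreasing along it. We solve \eqref{eq:hm} on $C_T\times S^1$, where $\partial_s$ is the complex derivative along the path, with the conditions
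\begin{equation}\label{eq:data}
u_0(0)=p,\qquad u_0'(0)=\mu\kappa,\qquad \tfrac12\big(u_n\pm u_n'/|n|\big)(\pm T)=\phi_n^\pm\quad(n\ne0).
\end{equation}
With $f=A(u)(\nabla u,\nabla u)$, this is equivalent to
\begin{equation}\label{eq:int}
\begin{split}
u_0(s)&=p+\mu\kappa s+\int_0^s(s-s')f_0(s')\,ds',\\
u_n(s)&=\mu^{|n|}\big(\phi_n^+e^{|n|s}+\phi_n^-e^{-|n|s}\big)\\
&\quad-\frac1{2|n|}\Big(\int_{-T}^se^{-|n|(s-s')}f_n(s')\,ds'+\int_s^Te^{-|n|(s'-s)}f_n(s')\,ds'\Big).
\end{split}
\end{equation}
Put $\rho(s)=|\mu|e^{|\re s|}\le1$ and
\[
\|v\|_j^2=\sum_n(1+|n|)^3\sup_{C_T}\rho^{-2j}|v_n|^2,\qquad \|u\|=|u_0(0)|+\|\nabla u\|_1 .
\]

\begin{lem}\label{lem:neck}
There are $\epsilon_0,\epsilon_1>0$ such that for $\|y\|<\epsilon_0$ and $T\in\Omega_{1/3}$, the system \eqref{eq:int} has a unique solution with $\|u\|\le\epsilon_1$. The end values $u^\pm=u(\pm T)\in H^{5/2}$ and $u_s^\pm=\partial_su(\pm T)\in H^{3/2}$, the Cauchy data at $s=0$, and the energy
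\[
\cN(y,T)=\frac12\int_{C_T}\int_{S^1}g(u)(\nabla u,\nabla u)\,d\theta\,ds
\]
are of class $\cB$. At $T=\infty$,
\begin{equation}\label{eq:ends}
u^\pm=p+\phi^\pm+O(\|y\|^2),\qquad \pm u_s^\pm=|\partial_\theta|\phi^\pm+O(\|y\|^2).
\end{equation}
\end{lem}

\begin{proof}
We have $\int_{C_T}\rho\,|ds|\le2+2|\nu|\le3$, so $\|u\|_0\le C\|u\|$. The sequences with $\sum(1+|n|)^3|v_n|^2<\infty$ form a convolution algebra, so $\|vv'\|_{j+j'}\le C\|v\|_j\|v'\|_{j'}$. Hence $u\mapsto f$ is holomorphic on a small ball, with $\|f\|_2\le C\|u\|^2$.

Next, $e^{-|\re(s-s')|}\rho(s')\le\rho(s)$ for all $s,s'\in C_T$, and $\rho(s')\le\rho(s)$ when $s'$ lies between $0$ and $s$. So the integral terms of \eqref{eq:int} have norm at most $C\|f\|_2$. The remaining terms have norm at most $C\|y\|$. All constants are independent of $T$. The contraction principle gives the solution, holomorphic in $y$, with $\|u\|\le C\|y\|$. The listed quantities are bounded, and \eqref{eq:ends} will follow from \eqref{eq:int} on letting $T\to+\infty$.

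To prove that they are of class $\cB$, let $\phi^\pm$ be trigonometric polynomials. Replace $y$ by $\epsilon y$ and expand $u=\sum_{m\ge1}\epsilon^mu^{(m)}$. We claim that $u^{(m)}$ has components in the ring
\[
\cQ=\sum_{k\geq0}\C[\mu,\nu]\,\mu^k\cP_k .
\]
This ring is stable under $\partial_s$. At $s=0$ and at $s=\pm T$, the Fourier coefficients of its elements are polynomials in $(\mu,\nu)$, and those of their $s$-derivatives at $s=0$ are divisible by $\mu$.

By induction and Lemma \ref{lem:null}, $\triangle u^{(m)}=\triangle W$ with $W\in\cQ$. By \eqref{eq:data}, the harmonic function $u^{(m)}-W$ is a finite combination of $1$, $\mu s$ and $\mu^{|n|}e^{\pm|n|s+\ii n\theta}$ with coefficients in $\C[\mu,\nu]$. This proves the claim. In the same way, each coefficient of the energy density lies in $\triangle\cQ$, so its integral is a polynomial in $(\mu,\nu)$.

Thus each listed quantity is a power series in $\epsilon$ whose coefficients are polynomials in $(\mu,\nu)$. By Cauchy's estimates, the series converges at $\epsilon=1$ uniformly in $T$. Trigonometric polynomials are dense, and the quantities are continuous in $y$ uniformly in $T$. So Lemma \ref{lem:closed} completes the proof.
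\end{proof}

\subsection{The variations of the energy}
Let $X$ be a directional derivative in $y$, or $\partial_T$, or $\cD$. Put
\[
\Theta(X)=X\cN-\int_{S^1}g(u^+)(u_s^+,Xu^+)\,d\theta+\int_{S^1}g(u^-)(u_s^-,Xu^-)\,d\theta .
\]
As in \eqref{eq:central}, write the Cauchy data of $u$ on $\{s=0\}$ as those of $p+qs+\sum_{n\geq1} H_n$. Here $q=\mu\kappa$, and $H_n$ is a combination of $e^{\pm n\zeta}$ and $e^{\pm n\bar\zeta}$. Give $q$ weight $1$ and $H_n$ weight $n$.

\begin{lem}\label{lem:theta}
We have $\Theta(\partial_y)=0$ and
\begin{align*}
\Theta(\partial_T)&=\int_{\{s=0\}}\big(g(u)(u_\theta,u_\theta)-g(u)(u_s,u_s)\big)\,d\theta,\\
\Theta(\cD)&=-2\pi\,g(p)(q,q)+\Psi_3+\Psi_4+O(|\nu|^5).
\end{align*}
Here $\Psi_k$ is a homogeneous polynomial of weight $k$ in $q,H_1,\dots,H_k$, with coefficients holomorphic in $p$. Every monomial of $\Psi_3$ contains a component of $q$, and $\Psi_3=0$ when $p=0$. If $p=q=0$ and $H_1=\re(\alpha e^\zeta+\gamma e^{-\zeta})$ for some vectors $\alpha,\gamma$, then $\Psi_4=-\pi\Rm(\alpha,\gamma,\bar\alpha,\bar\gamma)$.
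\end{lem}

\begin{proof}
By Lemma \ref{lem:closed} and density, it suffices to compute with the series $u\in\cQ[[\epsilon]]$ above, taking $\cD=\mu\partial_\nu$. Its coefficients are polynomials in the independent variables $\mu,T,s,e^{\pm s},e^{\pm\ii\theta}$. Let $\sigma$ be the derivation with $\sigma s=1$ which annihilates the other variables, including $e^{\pm s}$. Put
\[
\mathbf e=\frac12\int_{S^1}g(u)(\nabla u,\nabla u)\,d\theta,\qquad J(X)=\int_{S^1}g(u)(u_s,Xu)\,d\theta,
\]
and let $I\in\cQ[[\epsilon]]$ satisfy $\partial_sI=\mathbf e$. Then $\cN=I|_{s=T}-I|_{s=-T}$.

If a derivation $X$ commutes with $\partial_s$ and $\partial_\theta$, the first variation formula and \eqref{eq:hm} give $X\mathbf e=\partial_sJ(X)$. So $c(X)=XI-J(X)$ is independent of $s$. This applies to $\partial_y,\partial_T,\partial_s,\cD$ and $\sigma$. Evaluation at $s=\pm T$ commutes with $\partial_y$, while
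\[
\partial_T(W|_{s=\pm T})=\big((\partial_T\pm\partial_s)W\big)|_{s=\pm T},\qquad
\cD(W|_{s=\pm T})=\big((\cD\pm\sigma)W\big)|_{s=\pm T}.
\]
The last identity holds because $\cD$ annihilates $e^{\pm T}$. Hence
\[
\Theta(\partial_y)=0,\qquad\Theta(\partial_T)=2c(\partial_s),\qquad\Theta(\cD)=2c(\sigma).
\]
This proves the first two formulas. Let $[\,\cdot\,]$ denote the coefficient of $s^0e^{0s}$. Since $[\sigma W]=[\partial_sW]$ for every $W$,
\begin{equation}\label{eq:Psi}
\Theta(\cD)=2[\mathbf e]-2[J(\sigma)].
\end{equation}

By the definition of $\cQ$, the series $H_n$ is divisible by $\mu^n$. Apply \eqref{eq:rec} to $p$, $\kappa$ and $h_n=\mu^{-n}H_n$. The resulting formal solution $p+\sum\mu^kV_k$ has the same Cauchy data as $u$. It therefore equals $u$, by induction on the power of $\epsilon$. Substituting it in \eqref{eq:Psi} gives $\sum_{k\ge2}\Psi_k$, with $\Psi_k$ homogeneous of weight $k$ and divisible by $\mu^k$. The terms $k\ge5$ do not affect $P_5$. It remains to compute the first three polynomials, for which we may set $\mu=1$.

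\emph{Weight two.} Here $\partial V_1$ is $q/2$ plus multiples of $e^{\pm\zeta}$, and $\bar\partial V_1$ is $q/2$ plus multiples of $e^{\pm\bar\zeta}$. So $[\mathbf e]$ contributes $\pi g(p)(q,q)$, and $[J(\sigma)]$ contributes $2\pi g(p)(q,q)$. Thus $\Psi_2=-2\pi g(p)(q,q)$.

\emph{Weight three.} The rotation $\theta\mapsto\theta+\pi$ preserves \eqref{eq:Psi} and multiplies $H_n$ by $(-1)^n$. So each monomial of $\Psi_3$ has odd degree in $q$. If $p=0$, then $V_2=H_2$ by \eqref{eq:normal}. In that case $\Psi_3$ consists of pairings of $V_1$ with $H_2$, which vanish because the Fourier modes differ.

\emph{Weight four.} Let $p=q=0$. Then $\sigma V_1=\sigma V_2=0$, and $\partial H_2\cdot\bar\partial H_2$ has no constant term. The contributions of $V_3$ to \eqref{eq:Psi} cancel, because $V_1$ is harmonic and so
\[
\Big[\int\nabla V_1\cdot\nabla V_3\Big]=\Big[\partial_s\int\partial_sV_1\cdot V_3\Big]=\Big[\int\partial_sV_1\cdot\sigma V_3\Big].
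\]
By \eqref{eq:normal}, what remains is
\[
\Psi_4=-\frac43\Big[\int_{S^1}\Rm(H_1,\partial H_1,H_1,\bar\partial H_1)\,d\theta\Big].
\]
Write $2H_1=Z+\bar Z$ with $Z=\alpha e^\zeta+\gamma e^{-\zeta}$, and put $Z'=\partial Z$ and $k_0=\Rm(\alpha,\gamma,\bar\alpha,\bar\gamma)$. The constant term of $Z\otimes Z'$ is $\gamma\otimes\alpha-\alpha\otimes\gamma$. So the constant term of $\Rm(Z,Z',\bar Z,\bar Z')$ is $4k_0$, and by the Bianchi identity that of $\Rm(\bar Z,Z',Z,\bar Z')$ is $2k_0$. The other two terms have no constant part. Hence $\Psi_4=-\frac43\cdot2\pi\cdot\frac{6k_0}{16}=-\pi k_0$.
\end{proof}

\section{Analytic targets}\label{sec:an}

Let $u_i$ be as in Theorem \ref{thm:q}. It suffices to show that every subsequence has a further subsequence along which Theorems \ref{thm:q} and \ref{thm:energy} hold. So we pass to subsequences freely. By conformal invariance we may assume that the metric of $M$ is flat on the coordinate disk $B_1$.

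\subsection{Matching the neck with its complement}
Note that $\mu_i=e^{-T_i}=\sqrt{\lambda_i}/\delta$, and that $\eta\le2\delta\rho$ on the neck. Let $y_i$ be the data \eqref{eq:data} of $u_i(\xi_i+\cdot)$ in normal coordinates. By \eqref{eq:grad}, $\|y_i\|+\|u_i\|\le C\delta$ for large $i$, with $C$ independent of $\delta$. For small $\delta$, the neck is therefore the solution given by Lemma \ref{lem:neck} at $(y_i,T_i)$. The $\phi_i^\pm$ converge by (i) and (ii), so we may assume $y_i\to y_\infty$.

Let $\Sigma$ be the disjoint union of $\Sigma^+=M\setminus B_\delta$ and $\Sigma^-=\bar B_{1/\delta}$. We identify $\partial\Sigma^\pm$ with $\{s=\pm T\}$, and write $\partial_s=r\partial_r$ near both circles. Choose a cutoff $\chi$ supported in $B_{1/2}$ and equal to $1$ on $B_{1/4}$. For small $\xi\in\R^2$, the map $\psi_\xi(z)=z+\chi(z)\xi$ is a diffeomorphism of $M$. Let $E_\xi$ and $\tau_\xi$ be the energy and the tension field on $\Sigma$, for the metric pulled back by $\psi_\xi$ on $\Sigma^+$ and the flat metric on $\Sigma^-$. The maps
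\[
v_i=\big(u_i\circ\psi_{\xi_i},\ u_i(\xi_i+\lambda_i\,\cdot)\big)
\]
satisfy $\tau_{\xi_i}(v_i)=0$ and converge smoothly on $\Sigma$ to $v_\infty=(u_\infty,\omega)$.

Fix a bounded real extension operator $\mathrm{Ext}:H^{5/2}(\partial\Sigma)\to H^3(\Sigma)$ for sections of $v_\infty^*TN$. Our unknown is $\by=(y,\xi,w)$, where $w\in H^3\cap H_0^1$ is such a section. For $\by$ near $\by_\infty=(y_\infty,0,0)$ and large $T$, the map
\[
v=\exp_{v_\infty}\big(w+\mathrm{Ext}(\exp_{v_\infty}^{-1}u^\pm(y,T))\big)
\]
has boundary values $u^\pm(y,T)$. Define
\[
\cF(\by,T)=E_\xi(v)+\cN(y,T),\qquad G(\by,T)=\big(\tau_\xi(v),\ \partial_sv|_{\partial\Sigma^\pm}-u_s^\pm\big).
\]
We pull $\tau_\xi(v)$ back to $v_\infty^*TN$ by the differential of $\exp$, so that $G$ takes values in $H^1(\Sigma)\times H^{3/2}(\partial\Sigma)$.

Since $N$ is analytic, these expressions extend holomorphically to complex values of $\xi$, $w$, $u^\pm$ and $u^\pm_s$. By Lemma \ref{lem:neck}, $\cF$ and $G$ are of class $\cB$ near $\by_\infty$. There are real $\by_i=(y_i,\xi_i,w_i)\to\by_\infty$ for which $v=v_i$ at $T=T_i$. They satisfy
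\[
G(\by_i,T_i)=0,\qquad \cF(\by_i,T_i)=E(u_i).
\]
In particular $G(\by_\infty,\infty)=0$.

\begin{lem}\label{lem:fred}
If $\delta$ is small, $L=\partial_\by G(\by_\infty,\infty)$ has finite dimensional kernel and closed range.
\end{lem}

\begin{proof}
Let $\dot v$ be the variation of $v$ induced by $\dot\by$, and put
\[
\Lambda=\|L\dot\by\|+\|\dot v\|_{H^2}+|\dot p|+|\dot\kappa|+|\dot\xi|.
\]
All terms but the first are compact seminorms, so it suffices to prove $\|\dot\by\|\le C\Lambda$. The first component of $L\dot\by$ is the Jacobi operator applied to $\dot v$, up to sign and a term linear in $\dot\xi$. Hence $\|\triangle\dot v\|_{H^1}\le C\Lambda$.

On a collar of $\partial\Sigma^\pm$, let $t\ge0$ be the cylindrical distance to the boundary, so that $\partial_t=\pm\partial_s$. Let $W$ be $\dot v$, written in coordinates and cut off within the collar. Its Fourier coefficients satisfy
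\[
W_n'(0)+|n|W_n(0)=-\int_0^\infty e^{-|n|t}(\triangle W)_n\,dt .
\]
By the Cauchy--Schwarz inequality, $\|\pm\partial_s\dot v+|\partial_\theta|\dot v\|_{H^{3/2}(\partial\Sigma^\pm)}\le C\Lambda$.

On the boundary $\dot v=\dot u^\pm$, and $\partial_s\dot v-\dot u^\pm_s$ is the second component of $L\dot\by$. Differentiate \eqref{eq:ends} at $y_\infty$, using Cauchy's estimates and $\|y_\infty\|\le C\delta$. We obtain
\[
2\big\||\partial_\theta|\dot\phi^\pm\big\|_{H^{3/2}}\le C_0\delta\|\dot y\|+C\Lambda,
\]
with $C_0$ independent of $\delta$. For small $\delta$ this gives $\|\dot y\|\le C\Lambda$. The elliptic estimate for the Dirichlet problem then bounds $\dot v$, and hence $\dot w$, in $H^3$ by $C\Lambda$.
\end{proof}

Fix such a $\delta$. Let $\Pi$ be the orthogonal projection onto $\ker L\cong\C^d$, and choose a bounded operator $B$ with $BL=1-\Pi$. Consider the equation
\[
\Pi(\by-\by_\infty)+BG(\by,T)=x,\qquad x\in\ker L.
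\]
The derivative of its left side at $(\by_\infty,\infty)$ is the identity. For small $x$, and $T\in\Omega_r$ with $r$ small, the contraction principle gives a unique solution $\by(x,T)$ near $\by_\infty$. The iterates are of class $\cB$ and converge uniformly, so $\by(x,T)$ is of class $\cB$ by Lemma \ref{lem:closed}. By uniqueness, $\by_i=\by(x_i,T_i)$ with $x_i=\Pi(\by_i-\by_\infty)\to0$. The reduced energy
\[
F(x,T)=\cF(\by(x,T),T)
\]
is of class $\cB$, and $F(x_i,T_i)=E(u_i)$.

\subsection{Proof of Theorems \ref{thm:q} and \ref{thm:energy}}
We compute the derivatives of $\cF$ at $(\by_i,T_i)$. Since $G=0$ there, the first variation of $E_{\xi_i}$ at $v_i$ is
\[
-\int_{S^1}g(u^+)(u_s^+,\dot v)\,d\theta+\int_{S^1}g(u^-)(u_s^-,\dot v)\,d\theta .
\]
Hence
\[
\partial_w\cF=0,\qquad\partial_y\cF=\Theta(\partial_y),\qquad\partial_T\cF=\Theta(\partial_T),\qquad\cD\cF=\Theta(\cD)+O(\nu^5).
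\]
By Lemma \ref{lem:theta} and \eqref{eq:hopf}, $\partial_y\cF=0$ and $\partial_T\cF=0$. Also $E_\xi(v_i)$ differs by a constant from the energy of $u_i\circ\psi_{\xi_i}\circ\psi_\xi^{-1}$ on $M$. That energy is stationary at $\xi=\xi_i$ because $u_i$ is harmonic. So $\partial_\xi\cF=0$ as well.

By the chain rule, at $(x_i,T_i)$ we have
\[
\partial_xF=0,\qquad\partial_TF=0,\qquad\cD F=\Theta(\cD)+O(\nu^5).
\]
Proposition \ref{prop:sard} shows that $E(u_i)$ is eventually constant. By the energy identity, the constant is $E(u_\infty)+E(\omega)$. This proves Theorem \ref{thm:energy}.

Proposition \ref{prop:sard} also gives $\Theta(\cD)=o(\lambda_i^2)$. Let $p,q,H_n$ be the central data of $u_i$ in normal coordinates. By Lemma \ref{lem:theta},
\[
2\pi\,g(p)(q,q)=\Psi_3+\Psi_4+o(\lambda_i^2).
\]
Theorem \ref{thm:exp}, applied in these coordinates, gives $q=O(\lambda_i^{1/2})$ and $H_n=O(\lambda_i^{n/2})$. Hence $|\Psi_3|\le C\lambda_i|q|$ and $|\Psi_4|\le C\lambda_i^2$, and it follows that $|q|\le C\lambda_i$.

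Since $p\to0$, we now have $\Psi_3=o(\lambda_i^2)$. Moreover $\lambda_i^{-1/2}q\to0$ and $\lambda_i^{-1/2}H_1\to\re(\alpha e^\zeta+\gamma e^{-\zeta})$. So $\lambda_i^{-2}\Psi_4\to-\pi\Rm(\alpha,\gamma,\bar\alpha,\bar\gamma)$. This is \eqref{eq:curv} with $q$ in place of $q_i^\top$.

Finally, let $\Phi$ be the embedding of $N$, written in normal coordinates. The coefficient $q_i$ is the mean of $d\Phi(u)u_s$ over $\{s=0\}$, so
\[
q_i=d\Phi(p)q+\frac1{2\pi}\int_{\{s=0\}}d^2\Phi(p)(u-p,u_s)\,d\theta+O(\lambda_i^{3/2}).
\]
Thus $|q_i|\le C\lambda_i$. Since $d^2\Phi(0)$ takes values normal to $N$, we also get $q_i^\top=q+o(\lambda_i)$. By \eqref{eq:poho}, $\alpha\cdot\gamma=0$. This proves Theorem \ref{thm:q}.\qed

\subsection{The corollaries}
\begin{proof}[Proof of Corollary \ref{cor:pic}]
Harmonic spheres are weakly conformal, so $\gamma\cdot\gamma=0$. We have $\alpha\cdot\alpha=0$ by assumption, and $\alpha\cdot\gamma=0$ by Theorem \ref{thm:q}. If $\alpha\wedge\gamma\ne0$, these vectors span an isotropic plane, so $\Rm(\alpha,\gamma,\bar\alpha,\bar\gamma)>0$. This contradicts \eqref{eq:curv}. The two tangent planes are spanned by the real and imaginary parts of $\alpha$ and of $\gamma$, which gives the last assertion.
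\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:spec}]
Suppose that $u_i:M\to N$ are harmonic maps with distinct energies converging to $E_*$. No subsequence converges smoothly, because the \L ojasiewicz--Simon inequality \cite{Si} would make its energies eventually constant. Rescaling at a maximum point of $|\nabla u_i|$ therefore produces a bubble. Each bubble has energy at least $E_{\min}$. So if $E_*<2E_{\min}$, a subsequence has a single bubble, which contradicts Theorem \ref{thm:energy}.

If $M=S^2$, we first use this rescaling to reparametrize $u_i$ by M\"obius transformations. The weak limit is then nonconstant and has energy at least $E_{\min}$. The same argument now applies whenever $E_*<3E_{\min}$.
\end{proof}

\section{Two examples}\label{sec:ex}

We prove Theorem \ref{thm:ex}. In both cases $N=S^2\times(\R/2\pi\mathbb Z)$. We use polar coordinates $(\psi,\theta)$ on $S^2$ and the coordinate $h$ on the circle.

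\subsection{An analytic target}
Take the metric $\Phi(h)g_{S^2}+dh^2$ with $\Phi=2-\cos h$. The map $e^{t+\ii\theta}\mapsto(\psi(t),\theta,h(t))$ is harmonic if
\[
(\Phi\psi')'=\Phi\sin\psi\cos\psi,\qquad h''=\tfrac12\sin h\,(\psi'^2+\sin^2\psi).
\]
For small $\epsilon\ge0$, the strong unstable manifold of the equilibrium $(\psi,h)=(\pi,\epsilon)$ gives a solution with $\pi-\psi\sim2e^t$ as $t\to-\infty$. It depends continuously on $\epsilon$ and satisfies the first integral
\begin{equation}\label{eq:first}
\Phi\psi'^2+h'^2=\Phi\sin^2\psi .
\end{equation}
So it defines a weakly conformal harmonic map $w_\epsilon:\C\to N$. As $\epsilon\to0$ these converge locally smoothly to $\omega=w_0$, for which $h=0$ and $\psi=\pi-2\arctan e^t$.

Fix a small $\psi_0>0$, and let $\epsilon>0$ be small. Let $t_0$ be the first time at which $\psi=\psi_0$. Let $[t_0,t_1]$ be the maximal interval on which $|\psi|\le\psi_0$ and $h\le1$. Up to time $t_1$, the function $h'$ is positive and increasing. Hence $t_1<\infty$, and $\psi>0$ on this interval by \eqref{eq:first}.

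On $[t_0,t_1]$ we have $(\Phi\psi')'\ge\psi/2$ and $|\psi'|+|h'|\le C\psi$. So $\int_{t_0}^{t_1}\psi\,dt\le C\psi_0$. The oscillation of $h$ there is thus at most $C\psi_0$, and the energy is at most $C\psi_0^2<E_{\min}$. It follows that $h<1$ and $\psi(t_1)=\psi_0$. Also $t_1\to\infty$ as $\epsilon\to0$, because $\psi$ is strictly decreasing for $w_0$.

Put $\lambda=e^{-t_1}$ and $u(z)=w_\epsilon(z/\lambda)$. Along a sequence $\epsilon\to0$ these maps satisfy (i)--(iii), and $p_\infty$ is the point $\psi=h=0$. Since $|\psi'|\le\psi$, the limit $u_\infty$ has $\psi\ge\psi_0|z|$. In the standard frame at the pole, we therefore have $\alpha=a(e_1-\ii e_2)$ with $a>0$, and $\gamma=2(e_1+\ii e_2)$. So $\alpha\cdot\gamma=4a>0$, which proves (a).

\subsection{A closed domain}
Let $g_0$ be the product metric. For small $\tau>0$ put
\[
H^0_\tau(\psi)=\int_{\arcsin\tau}^\psi\frac{\tau\,d\psi'}{\sqrt{\sin^2\psi'-\tau^2}},\qquad \arcsin\tau\le\psi\le2\pi/3.
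\]
The double graph $h=\pm H^0_\tau$ is a smooth minimal annulus. Indeed, it is parametrized by the conformal harmonic map $(\psi(s),\theta,\tau s)$ with $\psi'^2=\sin^2\psi-\tau^2$. On the band $\pi/3\le\psi\le2\pi/3$ we have $H^0_\tau=\tau\log(1/\tau)+O(\tau)$ in every $C^k$.

Using a fixed cutoff inside the band, interpolate between $H_\tau^0$ and the constant $\tau\log(1/\tau)$, and call the result $H_\tau$. Then $S_\tau=\{h=\pm H_\tau(\psi)\}$ is an embedded sphere. Let $n$ be its unit normal pointing away from $\{h=0\}$. The mean curvature $m_\tau(\psi)=\operatorname{div}_{S_\tau}n$ is supported in the band and is $O(\tau)$ in every $C^k$. Put
\[
\varphi_\tau=-\frac{m_\tau\,(h^2-H_\tau^2)}{4H_\tau\sqrt{1+H_\tau'^2}},
\]
extended by zero outside the band. On $S_\tau$ we have $\varphi_\tau=0$ and $m_\tau+2\partial_n\varphi_\tau=0$. So $S_\tau$ is minimal for $e^{2\varphi_\tau}g_0$, with unchanged induced metric. Moreover $\varphi_\tau=O(1/\log(1/\tau))$ in every $C^k$ on $\{|h|\le1\}$.

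We now place these spheres in slabs accumulating at $\{h=0\}$, as is done with round spheres in \cite{LiW}. Choose cutoffs $\chi_i(h)$ with disjoint supports, equal to $1$ near $h=2^{-i}$. Let $S_i$ and $\varphi_i$ be the translates of $S_{\tau_i}$ and $\varphi_{\tau_i}$ by $2^{-i}$. Choose $\tau_i\to0$ so fast that $\chi_i=1$ near $S_i$ and $\|\chi_i\varphi_i\|_{C^i}\le2^{-i}$. Then $\exp(2\sum\chi_i\varphi_i)\,g_0$ is a smooth metric in which every $S_i$ is minimal.

Parametrize $S_i$ by a rotationally symmetric conformal map $u_i:S^2\to N$, so that the circles $\psi=\pi/3$ on the upper and lower sheets are $|z|=1$ and $|z|=\lambda_i$. Then $\lambda_i\to0$. Away from $0$, the $u_i$ converge to a conformal diffeomorphism $u_\infty$ onto $S^2\times\{0\}$. By the symmetry of $S_i$, the maps $u_i(\lambda_iz)$ converge to $\omega(z)=u_\infty(1/\bar z)$. The areas tend to $8\pi=E(u_\infty)+E(\omega)$, so there is no other bubble. Finally $\tilde\omega=u_\infty$ gives $\gamma=\bar\alpha\ne0$, and so $\alpha\cdot\gamma>0$. This proves (b).

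\end{document}
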